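\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QT}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
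\newcommand{\gt}{\widetilde{\mathfrak{g}}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\Comp}{\mathbf{Comp}}
\newcommand{\Sk}{\mathbf{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\brak}[1]{\left\langle #1\right\rangle}
\renewcommand{\b}[1]{\overline{#1}}

\title[Annular web algebras and Koszul duality]{Annular $SL(N)$ web algebras are Koszul dual to noncommutative Springer resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify annular $SL(N)$ web algebras, for every $N$ and every boundary condition, with Ext algebras of coherent sheaves on resolved Slodowy slices. In characteristic zero the indecomposable summands of webs are the simple exotic sheaves, and the web algebra is Koszul dual to the noncommutative resolution of Bezrukavnikov and Mirkovi\'c. For $N=2$ this holds in all characteristics, so annular arc algebras are Koszul over the integers. The main technical step is a rigidity theorem, which recovers anchored foam evaluation from a short list of axioms.
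\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Arc and web algebras \cite{Kh,MPT,Ma} extend link homology to tangles. They also connect it to geometry, since planar arc algebras can be built from the components of Springer fibers \cite{SW} and tangles act on coherent sheaves on closely related varieties \cite{CK}. These categories of sheaves are too large to be described by planar webs. They carry line bundles, which move boundary points around a circle, and this suggests that the right surface is the annulus.

Akhmechet, Khovanov and Zhang \cite{AKZ} used anchored foams \cite{AK} to define equivariant annular $SL(2)$ and $SL(3)$ web algebras. They showed that non-elliptic annular $SL(3)$ webs correspond to closed lattice paths, and that the $SL(2)$ algebras are generated in degrees zero and one. They asked whether the latter algebras are Koszul, and left open which $SL(3)$ webs give indecomposable modules.

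On the geometric side, Bezrukavnikov and Mirkovi\'c \cite{BM} attached to each resolved Slodowy slice a noncommutative resolution. Its modules, called \emph{exotic sheaves}, govern representations of Lie algebras in positive characteristic. For nilpotents with two Jordan blocks, Anno and Nandakumar \cite{An,AN} labeled the simple exotic sheaves by annular matchings, computed the Ext groups between them as vector spaces, and conjectured a rule for the multiplication. Ehrig and Tubbenhauer \cite{ET} studied a combinatorial version of this algebra. In higher rank there are comparisons with annular webs and canonical bases in K-theory \cite{CK2,DK}, and descriptions of the exotic category through categorical actions \cite{CKo} and cylindrical KLRW algebras \cite{We}. To our knowledge the Ext algebra has not been identified with an algebra of foams, even for $N=2$. We do this for all $N$.

Let $\kk$ be an algebraically closed field and $R=\kk[\alpha_1,\dots,\alpha_N]$, with $\deg\alpha_i=2$. Fix boundary labels $\bk=(k_1,\dots,k_m)$ with $0<k_p<N$ and $\sum k_p=n=Nd$. The annular web algebra and its non-equivariant quotient are
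\[
H^\bk=\bigoplus_{v,w}\brak{\b vw},\qquad \b H^\bk=H^\bk/(\alpha_1,\dots,\alpha_N),
\]
graded so that the unit has degree zero. For $N=2,3$ these are the algebras of \cite{AKZ} over $\kk$. For $N\geq4$ we use the anchored $\mathfrak{gl}_N$ foams of \cite{Akh}; see Section \ref{sec:foams}. Let $e\in\mathfrak{gl}_n$ be nilpotent with $N$ Jordan blocks of size $d$, let $\Sigma$ be a transverse slice at $e$, and set
\[
X_\bk=\{(F,s)\mid F\text{ a flag of type }\bk,\ s\in\Sigma,\ sF_p\subset F_{p-1}\}.
\]
A $\Gm$-action contracts $X_\bk$ onto the fiber $Z_\bk$ over $e$.

\begin{theorem}\label{thm:ext}
In any characteristic there are complexes $\F_w$ of coherent sheaves on $X_\bk$ and an isomorphism of graded algebras
\[
\b H^\bk\cong\bigoplus_{v,w}\Ext^*(\F_v,\F_w).
\]
The bounded homotopy category of finitely generated graded projective $\b H^\bk$-modules is equivalent to the bounded derived category of $\Gm$-equivariant coherent sheaves on $X_\bk$ supported on $Z_\bk$. Up to shift, there are as many indecomposable projectives as closed lattice paths whose $p$-th step is a weight of $\Lambda^{k_p}\kk^N$.
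\end{theorem}

Let $A_\bk$ be the noncommutative resolution derived equivalent to $X_\bk$, recalled in Section \ref{sec:koszul}. Let $\mu$ be the moment map of the maximal torus of $PGL_N$ acting on $X_\bk$. Our main result is the following.

\begin{theorem}\label{thm:koszul}
Suppose that $\operatorname{char}\kk=0$ or that $N=2$. Then the indecomposable summands of the $\F_w$ are, up to shift, exactly the simple exotic sheaves supported on $Z_\bk$. The basic algebras of $\b H^\bk$ and of $H^\bk/(\alpha_N)$ are Koszul. Their Koszul duals are the basic algebras of $A_\bk$ and of $A_\bk/(\mu)$, respectively.
\end{theorem}

For $N=2$ this determines the multiplication in the Anno--Nandakumar algebra for two equal blocks (we have not compared signs with their conjectural rule). It also answers the Koszulity question of \cite{AKZ} over $\Z$. Further consequences, given in Section \ref{sec:applications}, are an indecomposability criterion for web modules, a description of the principal block of the restricted enveloping algebra of $\mathfrak{sl}_N$ by annular foams, and a construction of annular Khovanov--Rozansky homology from coherent sheaves.

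The proof does not check foam relations between Fourier--Mukai kernels. In Section \ref{sec:systems} we isolate a few properties of anchored foams in the notion of a \emph{web system}. In Section \ref{sec:rigidity} we show that these properties and one sign determine the web algebras. The method is to compare lattices in a semisimple deformation, an idea used in \cite{AJS} and, for foams, in \cite{ETW}. In Section \ref{sec:geometry} we build a web system from matrix factorizations on Grothendieck resolutions. This is modeled on Riche's Koszul duality \cite{Ri2}, which concerns the case $e=0$. Section \ref{sec:koszul} proves Theorem \ref{thm:koszul}; for $N\geq3$ it relies on the positivity theorem of \cite{BM}.

\section{Annular web systems}\label{sec:systems}

\subsection{Directed webs}

Fix $N\geq2$, $d\geq1$ and $n=Nd$. From now on $\bk$ may be any composition of $n$. We picture it as labeled points on a circle. We also identify it with the $n$-periodic partition of $\Z$ into intervals, called \emph{blocks}, that cuts $\{1,\dots,n\}$ into pieces of sizes $k_1,\dots,k_m$. A morphism $\bk\to\bk'$ is an integer $j$ such that translation by $j$ takes each block of $\bk$ to a union of blocks of $\bk'$. Morphisms compose by addition. The resulting category $\Comp$ is generated by \emph{splits}, \emph{rotations} and inverse rotations:
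\[
\sS:(\dots,a+b,\dots)\xrightarrow{\ 0\ }(\dots,a,b,\dots),\qquad
\rho:(k_1,\dots,k_m)\xrightarrow{\ k_m\ }(k_m,k_1,\dots,k_{m-1}).
\]
A \emph{merge} $\sM$ is the formal reverse of a split. The same letters denote composites of splits or of merges. A \emph{full} split is one that ends at $(1^n)$.

A \emph{directed web} $w$ is a composable sequence of splits, merges and $\rho^{\pm1}$, drawn in the annulus with all edges pointing outward. Its \emph{winding} $\wind(w)$ is the sum of the integers $j$, and $\b w$ is the reversed sequence. It is \emph{closed} if it begins and ends at $\bo=(N^d)$. For $0<k<N$ the \emph{circle} $C_k$ is the closed web
\[
\bo\xrightarrow{\ \sS\ }(N-k,k)^d\xrightarrow{\ \rho\ }(k,N-k)^d\xrightarrow{\ \sM\ }\bo,
\]
and $C_N$ is the rotation of $\bo$. Erasing the $N$-labeled edges of $C_k$ leaves an essential circle.

A \emph{state} of $\bk$ assigns to the $p$-th point a set of $k_p$ colors from $[N]=\{1,\dots,N\}$, using each color $d$ times. States are the closed lattice paths of Theorem \ref{thm:ext}. A \emph{coloring} of a web is a choice of states at all levels in which the colors of the thick edge at each vertex are the disjoint union of those of the other two.

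Let $P_\bk=\kk[x_1,\dots,x_n]^{S_{k_1}\times\dots\times S_{k_m}}$, with $\deg x_i=2$, be the ring of \emph{dots}. A state gives a homomorphism $P_\bk\to R$ by substituting the $\alpha_i$ with the given colors. For a split $\bk\to\bk'$ that creates the blocks $I,J$, put $r=\prod_{i\in I,j\in J}(x_i-x_j)$. Let $\partial:P_{\bk'}\to P_\bk$ send $f$ to the sum of $f/r$ over all shuffles of $I$ and $J$. For sets of colors we write $r(A,B)=\prod_{a\in A,b\in B}(\alpha_a-\alpha_b)$. Finally, $K$ denotes $R$ with all nonzero homogeneous elements inverted.

\begin{definition}\label{def:system}
A \emph{web system} is a pseudofunctor $\bk\mapsto\C_\bk$ from $\Comp$ to graded additive $R$-linear categories, with an object $\one\in\C_\bo$ and compatible actions of the $P_\bk$ on the identity functors, such that the following hold.
\begin{enumerate}[label=(W\arabic*)]
\item Graded Hom spaces are free $R$-modules of finite rank, and $\End(\one)=R$.
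\item The functor $\sS$ of a split $\bk\to\bk'$ has a right adjoint $\sM$, and the natural map $P_{\bk'}\otimes_{P_\bk}\id\to\sM\sS$ is an isomorphism.
\item The map $\partial:\sM\sS\to\id$ is the counit of an adjunction $\sM\dashv\sS$, up to shift. The action of $r$ on $\C_{\bk'}$ factors through $\sS\sM$.
\item Over $K$, every eigenvalue of $P_\bk$ on a Hom space is a state.
\item For $1\leq k\leq N$ the object $C_k\one$ is a sum of equally shifted copies of $\one$, indexed by the $k$-subsets $A\subset[N]$. Dots on a $k$-labeled edge act on the summand $A$ through the colors $A$.
\end{enumerate}
\end{definition}

Each directed web thus acts as a functor. By (W1) and (W4), $\C_\bk=0$ when some $k_p>N$. We call the unit $\id\to\sS\sM$ the \emph{zip} and the counit $\sS\sM\to\id$ the \emph{unzip}.

\subsection{Web systems from anchored foams}\label{sec:foams}

In each of the following examples the objects are sums of shifted webs in the punctured disk, and $\Hom(v,w)$ is the state space $\brak{\b vw}$. Functors are given by attaching a web along the boundary circle. We use these results of \cite{AK,Akh}: state spaces are free of finite rank; the usual local foam relations hold away from the anchor line; and anchored disks, one for each label, decompose an innermost essential circle into copies of the empty web. The first gives (W1) and the last gives (W5). The digon, bubble and disk removal relations give (W2) and (W3), where for $SL(2)$ and $SL(3)$ we include delooping, the sphere relations and neck cutting. Since evaluation is a sum over colorings, a polynomial in the dots that vanishes on all states acts by zero. This gives (W4). It remains to specify the pseudofunctors and the dots.

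\subsubsection*{$SL(3)$} Read the labels $1,2$ as the signs $+,-$ and erase points labeled $3$. Splits become vertices or cups, $\one$ is the empty web, and the coherence isomorphisms are isotopies. If $X$ is the dot at a boundary point, then the polynomial $\prod(t-x_i)$ of that point acts as $t-X$ at a $+$ and as $\prod_i(t-\alpha_i)/(t-X)$ at a $-$.

\subsubsection*{$SL(2)$} Erase points labeled $2$. At a remaining point let $x_i$ act as $X$ for odd $i$ and as $\alpha_1+\alpha_2-X$ for even $i$. Rotation has to be adjusted to respect this rule. Let $\iota$ act on an anchored cobordism by exchanging the anchor labels, replacing each dot by $\alpha_1+\alpha_2-X$, and multiplying by $\sqrt{-1}$ raised to the degree of the undotted cobordism. This preserves the evaluation of closed surfaces \cite[Section 2]{AK}, so $\iota$ is an $R$-linear automorphism that commutes with all tangle functors. A morphism $j$ of $\Comp$ acts by its flat tangle followed by $\iota^j$.

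\subsubsection*{$\mathfrak{gl}_N$} The evaluation of \cite{Akh} sums the Robert--Wagner terms \cite{RW} over the colorings that agree with the anchor labels $\ell(p)\subset[N]$. It then multiplies by
\begin{equation}\label{eq:anchor}
\prod_{p}\ \prod_{i<j,\ |\{i,j\}\cap\ell(p)|=1}(\alpha_i-\alpha_j)^{1/2}.
\end{equation}
Take webs with outgoing boundary points $\bk$ and with $d$ further incoming points labeled $N$ at the basepoint. The object $\one$ consists of $d$ nested $N$-labeled arcs. A rotated point has to cross the $d$ extra strands. A crossing of a $k$-edge with an $N$-edge is represented by the web with one rung labeled $N-k$. These crossings satisfy the Reidemeister moves and slide past vertices, by isomorphisms that are unique up to scalars \cite{ETW}. Choose such an isomorphism for the full split of each label. Normalize the one for $a+b\to(a,b)$ so that it is compatible with the choices for $a$, $b$ and $a+b$. Full splits are faithful, so these isomorphisms respect associativity and we obtain a pseudofunctor. Reidemeister II moves turn $C_k\one$ into the disjoint union of $\one$ and an essential circle.

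\medskip
For $N\geq4$ we define $H^\bk$ using any finite set of $\mathfrak{gl}_N$ webs such that every web is a summand of a sum of shifts of its members. We show in Section \ref{sec:proofext} that such sets exist. Different choices give graded Morita equivalent algebras.

\begin{lemma}\label{lem:directed}
In each of these systems, any web is isomorphic to a shift of some $w\one$, with $w$ directed, once sufficiently many labels $N$ are appended to $\bk$ and $d$ is increased accordingly.
\end{lemma}

\begin{proof}
Appending a label $N$ does not change the Hom spaces. Now pass to ladder form as in \cite[Section 5]{CKM}. Put the web in Morse position for the radius, and read an inward $k$-edge as an outward $(N-k)$-edge. Minima become splits of new $N$-edges and maxima become merges into new $N$-edges. Extend the new edges radially to the center and to the boundary, crossing other edges by directed webs $(k,N)\to(k,N-k,k)\to(N,k)$ and their mirror images. For $SL(2)$ and $SL(3)$ this is an isotopy. For $\mathfrak{gl}_N$ it is a sequence of moves that create, slide and reconnect $N$-edges or remove $N$-circles, and each of these is an isomorphism.
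\end{proof}

\subsection{Closed webs and circles}

Let $\Sk$ be the $\Q(q)$-linear category spanned by directed webs, modulo the relations below. When comparing with functors, a merge of $(a,b)$ stands for $q^{-ab}\sM$.
\begin{enumerate}[label=(R\arabic*)]
\item Composites that agree in $\Comp$ are equal, and so are their reverses.
\item For the split $a+b\to(a,b)$ we have $\sM\sS=\genfrac[]{0pt}{}{a+b}{a}\id$.
\item A split and a merge at different points commute.
\item For $k\geq2$, the square $(k,1)\to(k-1,1,1)\to(k-1,2)\to(k-1,1,1)\to(k,1)$ equals $\sS\sM+[k-1]\id$, where $\sS\sM$ passes through $(k+1)$. The mirror image also holds.
\item A web with a label larger than $N$ is zero.
\end{enumerate}
The next statement is close to the Shi--Lusztig theory of cells in affine type $A$. We give a direct proof.

\begin{proposition}\label{prop:span}
(a) In $\Sk$, every closed web is a linear combination of products of $C_1,\dots,C_N$ and $C_N^{-1}$.

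(b) Every web from $\bo$ to $(k,N-k,N^{d-1})$ without rotations is a multiple of the split.
\end{proposition}

\begin{proof}
Let $B_i$, $i\in\Z/n$, be the endomorphism of $(1^n)$ that merges and splits the points $i,i+1$. By (R1)--(R4), the $B_i$ and $\rho$ define a homomorphism from the extended affine Hecke algebra $\mathbb H$ of $GL_n$, with $B_i$ the images of the Kazhdan--Lusztig generators. The Kazhdan--Lusztig element $b_k$ of the longest element of $S_k$ maps to the full merge and split of $k$ points. Indeed, both satisfy the recursion $b_kB_kb_k=[k-1]!\,(b_{k+1}+[k-1]b_k)$. By (R5), $b_k\mapsto0$ for $k>N$. Inserting digons at every level shows that each web is a multiple of $\sM h\sS$, with $h\in\mathbb H$ and with $\sS$, $\sM$ full.

In (b) the element $h$ lies in the finite Hecke algebra. The only partition with parts at most $N$ that dominates $\bo$ is $\bo$ itself, and it has one semistandard tableau of content $(k,N-k,N^{d-1})$. So (b) follows from Young's rule.

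For (a), let $\se\in\mathbb H$ be the symmetrizing idempotent of $S_N^d$, and let $h_x$ be the standard basis. The algebra $\se\mathbb H\se$ has the basis $[x]=\se h_x\se$, where $x$ runs over the periodic permutations of $\Z$ that are longest in their double cosets. We show by induction on length that $[x]$ maps into the span of products of circles. Order $\Z$ by setting $i\prec j$ if $i<j$ and $x(i)<x(j)$. The blocks of $\bo$ and their preimages under $x$ are antichains, so this order has width $u$ with $N\leq u\leq n$. By Dilworth's theorem $\Z$ is a union of $u$ chains.

Suppose that $u>N$. Take an antichain $Y$ of size $u$, and let $\Delta$ be the lower set generated by all $Y-jn$ with $j\geq0$. Each $Y-jn$ meets every chain, so the top elements of $\Delta$ on the $u$ chains form an antichain $Y'$. The set $\Delta\setminus(\Delta-n)$ contains $Y'$ and has one element in each residue class. List it compatibly with $\prec$, ending with $Y'$ in increasing order, and extend the list periodically. This list, and the one with each translate of $Y'$ reversed, are both linear extensions of $\prec$. They give a factorization $x=yw_0z$ with additive lengths, where $w_0$ is the longest element of $S_u$. The element $\se h_yb_uh_z\se$ maps to zero. It is a combination of $[x]$ and shorter basis elements, and the coefficient of $[x]$ is positive at $q=1$. This settles the case $u>N$.

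Suppose that $u=N$. Each chain meets each block, and each preimage of a block, exactly once. So $x$ moves all elements of the $i$-th chain by the same number $\lambda_i$ of blocks. We may assume $\lambda_1\geq\dots\geq\lambda_N$. This weight determines $x=x_\lambda$, which has length $d\sum_{i<j}(\lambda_i-\lambda_j+1)$. A product $[x_\lambda][x_{\lambda'}]$ involves only elements below the Demazure product, whose length is at most $\ell(x_\lambda)+\ell(x_{\lambda'})-\ell(x_0)=\ell(x_{\lambda+\lambda'})$. Setting $q=1$ shows that $[x_{\lambda+\lambda'}]$ occurs, so all other terms are shorter. Finally, the fundamental weights give multiples of $C_1,\dots,C_N$, and $(-1,\dots,-1)$ gives a multiple of $C_N^{-1}$.
\end{proof}

\section{Rigidity of web systems}\label{sec:rigidity}

\subsection{Localization}\label{sec:localization}

Let $\C$ satisfy (W1)--(W4). The idempotent completion of $K\otimes_R\C_\bk$ is a direct sum of categories $\C_c^K$, one for each state $c$.

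\begin{lemma}\label{lem:blocks}
For a split, the component $\C^K_c\to\C^K_{c'}$ of $\sS$ is an equivalence if $c'$ refines $c$, and is zero otherwise.
\end{lemma}

\begin{proof}
The colors at one point are distinct. Hence $P_\bk\subset P_{\bk'}$ is \'etale over $c$, and the points above $c$ are its refinements. By (W2) the corresponding components are fully faithful and the others vanish. If $c'$ refines $c$ then $r$ is invertible on $\C^K_{c'}$. By (W3) every object of $\C^K_{c'}$ is then a summand of an object in the image.
\end{proof}

A \emph{lifted state} $\hat c$ of $\bk$ assigns a block to each $(i,m)\in[N]\times\Z$. We require that $\hat c(i,m)<\hat c(i,m+1)$, that $\hat c(i,m+d)=\hat c(i,m)+n$, and that a block of size $k$ be used $k$ times. Forgetting $m$ gives a state $c$. The group $\Z^N$ acts simply transitively on the lifts of $c$ by $(\lambda\hat c)(i,m)=\hat c(i,m+\lambda_i)$. A morphism $\hat c\to\hat c'$ is a morphism $j$ of $\Comp$ with $\hat c'(i,m)\subset\hat c(i,m)+j$ for all $(i,m)$. By Lemma \ref{lem:blocks} it induces an equivalence $\C^K_c\to\C^K_{c'}$. Fix a lift $\hat c_0$ of the unique state of $\bo$.

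\begin{lemma}\label{lem:section}
There are objects $L_{\hat c}\in\C^K_c$ with $L_{\hat c_0}=\one$, and for each morphism $\hat c\to\hat c'$ an isomorphism from the image of $L_{\hat c}$ to $L_{\hat c'}$, compatible with composition. Each map $\one\to L_{\lambda\hat c_0}$ extends uniquely to a compatible family of maps $L_{\hat c}\to L_{\lambda\hat c}$.
\end{lemma}

\begin{proof}
A lifted state defines a periodic weak order on $[N]\times\Z$. There is one morphism $\hat c\to\hat c'$ if the second order refines the first, and none otherwise. These orders index the faces of the affine braid arrangement that make up the open convex set
\[
\{(u_{i,m})\mid u_{i,m}<u_{i,m+1},\ u_{i,m+d}=u_{i,m}+1\}\subset\mathbb R^n .
\]
So the category of lifted states has contractible nerve. A pseudofunctor on it that takes all morphisms to equivalences is therefore equivalent to a constant one.
\end{proof}

Put $\QT_\lambda=\Hom(\one,L_{\lambda\hat c_0})$. Composition of families makes $\QT=\bigoplus_\lambda\QT_\lambda$ a $K$-algebra with $\QT_0=K$. A coloring $\gamma$ of a web $w$ that begins at $\bo$ lifts uniquely to a path of lifted states from $\hat c_0$ to some $\hat c(\gamma)$. The two lemmas give a decomposition over $K$,
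\begin{equation}\label{eq:decomp}
w\one\cong\bigoplus_\gamma L_{\hat c(\gamma)} .
\end{equation}
Thus $\Hom(v\one,w\one)$ is an $R$-lattice in a space of matrices. The entry at $(\gamma',\gamma)$ lies in $\QT_\lambda$ if $\hat c(\gamma')=\lambda\hat c(\gamma)$, and is zero if the boundary states differ. Composition is matrix multiplication, and applying a web to a morphism repeats its entries. Every $\lambda$ that occurs satisfies
\begin{equation}\label{eq:winding}
\lambda_1+\dots+\lambda_N=\wind(w)-\wind(v).
\end{equation}
Indeed, the average midpoint of the blocks $\hat c(i,m)$, $1\leq m\leq d$, changes by $j$ under a morphism $j$ and by $\sum\lambda_i$ under $\lambda$.

\subsection{Structure maps}

A \emph{structure map} is a natural transformation between webs built from dots, coherence isomorphisms, units and counits. In the decomposition \eqref{eq:decomp} it is a matrix over $K$ that \emph{does not depend on the system}. Namely, dots act through the colors. Coherence isomorphisms, the unit $\id\to\sM\sS$ and the unzip have entry $1$ at matching colorings. At a split colored $(A,B)$ the map $\partial$ has entry $r(A,B)^{-1}$, and so the zip has entry $r(A,B)$.

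Consider the two webs between $(a,b+c)$ and $(a+b,c)$, in either direction: the web $\mathrm I$ through $(a+b+c)$ and the web $\mathrm H$ through $(a,b,c)$. We allow $b=0$. The mates of associativity under the two adjunctions are structure maps $\beta:\mathrm I\to\mathrm H$ and $\beta^*:\mathrm H\to\mathrm I$. At a coloring $(A,B,C)$ of $\mathrm H$ with $A\cap C=\varnothing$ their entries are $1$ and $r(A,C)$, respectively. All other entries vanish.

\begin{lemma}\label{lem:relations}
Relations (R1)--(R4) lift to structure maps that are isomorphisms on all objects $w\one$.
\end{lemma}

\begin{proof}
This is clear for (R1) and (R2). For (R3), the two mates of the coherence isomorphism have identity matrices. In (R4), let $(A,b)$ and $(A',b')$ be the colors at the two ends of the square. Let $a\in A$ be the color of the first rung, and put $A_a=A\setminus\{a\}$.

Map $\sS\sM$ to the square by creating a $(k-1,2)$ digon and applying $\beta$ twice. Call this map $\phi$, and define $\phi^*$ in the other direction using $\beta^*$ and $\partial$. For $0\leq j\leq k-2$, let $\psi_j$ map $\id$ to the square by creating a $(k-1,1)$ digon, putting $j$ dots on its right edge, and zipping. Define $\psi_j^*$ by the unzip, $j$ dots and $\partial$. The nonzero entries are
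\begin{align*}
\phi&=1, & \phi^*&=r(A_a,b')/r(A_a,a) &&\text{if }b\notin A,\\
\psi_j&=\alpha_a^j(\alpha_a-\alpha_b), & \psi_j^*&=\alpha_a^j/r(A_a,a) &&\text{if }b'=b.
\end{align*}
Lagrange interpolation gives $\phi^*\phi=1$ and $\psi_i^*\phi=0$. It also shows that $\psi_i^*\psi_j$ is $0$ for $i+j<k-2$ and $\pm1$ for $i+j=k-2$. Hence $(\phi,\psi_0,\dots,\psi_{k-2})$ is split injective. Its source and target have the same number of colorings, so the complement vanishes over $K$, and hence vanishes by (W1). When $k=N$ the map $\phi$ is absent.
\end{proof}

Now assume (W5). The colorings of $C_k$ are indexed by the color set $A$ of its $k$-edges, and they end at $\varepsilon_A\hat c_0$, where $\varepsilon_A$ is the indicator vector. So (W5) says that $\Hom(\one,C_k\one)=\bigoplus_ARt_A$ for invertible homogeneous elements $t_A\in\QT_{\varepsilon_A}$. In particular $t_1,\dots,t_N$ have the same degree, and $\QT_\lambda=K\,t_1^{\lambda_1}\cdots t_N^{\lambda_N}$.

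\begin{lemma}\label{lem:torus}
If $A\cap B=\varnothing$ then $t_At_B\in\kk^\times\, r(A,B)^d\,t_{A\cup B}$.
\end{lemma}

\begin{proof}
Let $a=|A|$ and $b=|B|$. The middle of $C_aC_b$ consists of $d$ webs $\mathrm I$ from $(b,N-b)$ to $(N-a,a)$. Replacing each by the web $\mathrm H$ through $(b,N-a-b,a)$ gives $C_{a+b}$ with an $(a,b)$ digon on each of its $d$ edges labeled $a+b$. Creating these digons and applying $\beta^*$ defines a structure map
\[
\nu:C_{a+b}\to C_aC_b
\]
with entries $r(B,A)^d$. Using $\beta$ and $\partial$ gives a map in the other direction, with entries $r(A,B)^{-d}$ at disjoint $A,B$. Both maps preserve the lattices. The lattice of $C_aC_b$ has one generator for each coloring, namely the product of $t_A$ and $t_B$. So this product and $r(A,B)^dt_{A\cup B}$ generate the same $R$-module. The other order follows by symmetry.
\end{proof}

Let $U$ be the $\kk$-span of $t_1,\dots,t_N$. Identify $R\otimes U\otimes U$ with $\Hom(\one,C_1C_1\one)$ by $t_i\otimes t_j\mapsto C_1(t_j)\circ t_i$. By the lemma,
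\[
\nu(t_{\{i,j\}})=c_{ij}\,t_i\otimes t_j+c_{ji}\,t_j\otimes t_i,\qquad c_{ij},c_{ji}\in\kk^\times .
\]
We call the system \emph{alternating} if $c_{ji}=-c_{ij}$ for all $i\neq j$. Comparing with the entries of $\nu$, this means that $t_it_j=(-1)^{d-1}t_jt_i$.

\begin{lemma}\label{lem:foamalt}
The $SL(3)$ and $\mathfrak{gl}_N$ foam systems are alternating.
\end{lemma}

\begin{proof}
Take the $t_A$ to be anchored disks. Up to a common sign, $c_{ij}$ and $c_{ji}$ are evaluations of the same closed foam with three anchor points, with the labels $i$ and $j$ exchanged. Each is a sum of unanchored terms times the anchor factor. The transposition of $\alpha_i$ and $\alpha_j$ exchanges the two sums. The factor is the same for both foams. It is \eqref{eq:anchor} for the labels $\{i\},\{j\},\{i,j\}$, or the Vandermonde determinant in the case of $SL(3)$ \cite[Section 4]{AK}. The transposition changes its sign, and $c_{ij}$ is a constant.
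\end{proof}

\subsection{The rigidity theorem}

\begin{theorem}\label{thm:rigidity}
Let $\C$ and $\C'$ be web systems, both alternating if $N\geq3$. After shifting each $w\one$ by a multiple of $\wind(w)$, there are graded $R$-linear isomorphisms
\[
\Hom_\C(v\one,w\one)\cong\Hom_{\C'}(v\one,w\one)
\]
that respect composition. For $v=\id$ they commute with structure maps.
\end{theorem}

\begin{proof}
By \eqref{eq:winding} we can choose the shifts so that the $t_i$ and $t_i'$ have degree zero. Identify $\QT$ with $\QT'$ by any $K$-linear map that takes each monomial in the $t_i$ to a nonzero scalar multiple of the same monomial in the $t'_i$. The two Hom spaces become lattices in one space of matrices. We claim that they are equal.

For a closed web $w$, let $\Lambda$ and $\Lambda'$ be the two lattices $\Hom(\one,w\one)$. Let $h(w)\in\Q(q)$ be the Hilbert series of $(\Lambda+\Lambda')/(\Lambda\cap\Lambda')$. The isomorphisms of Lemma \ref{lem:relations} have the same matrices in both systems, so $h$ defines a linear functional on closed webs in $\Sk$. For a product of circles, the lattices are generated by products of the $t_A^{\pm1}$, one for each coloring. These agree up to scalars by Lemma \ref{lem:torus}. Hence $h=0$ by Proposition \ref{prop:span}(a). The adjunction $\Hom(v\one,w\one)\cong\Hom(\one,\b vw\one)$ is given by the same formula in both systems, and the claim follows.

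If both systems are alternating, then $t_i\mapsto t_i'$ is an algebra isomorphism, so composition is preserved. If $N=2$, replace each entry $t$ of a morphism $v\one\to w\one$ by $t_1^{-\wind(w)}\,t\,t_1^{\wind(v)}$, and do the same in $\C'$. This respects composition. By \eqref{eq:winding} all entries now lie in the commutative ring $K[(t_1^{-1}t_2)^{\pm1}]$, which we identify with its counterpart for $\C'$. For each pair $v,w$ this identification is of the kind covered by the claim.
\end{proof}

\section{A web system of matrix factorizations}\label{sec:geometry}

Functors between categories of sheaves are derived throughout.

\subsection{Tilting bundles and rotation}

Let $V=\kk^n$ and $\g=\mathfrak{gl}(V)$. Let $\gt_\bk$ be the variety of pairs $(F,x)$, where $F$ is a flag of type $\bk$ and $x\in\g$ preserves $F$, and write $\gt=\gt_{(1^n)}$. The characteristic polynomials $f_p$ of $x$ on $F_p/F_{p-1}$ make $P_\bk$ a ring of functions on $\gt_\bk$. A split gives a proper map $\pi:\gt_{\bk'}\to\gt_\bk$. These varieties have the same dimension and trivial canonical bundles, so $\pi^!\cong\pi^*$.

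The \emph{regular locus} is the open set where $V$ is a cyclic $\kk[x]$-module. Its complement has codimension at least two. On it, $F$ is the same thing as a factorization $f_1\cdots f_m$ of the characteristic polynomial of $x$, and $\pi^*,\pi_*$ are induction and restriction along $P_\bk\subset P_{\bk'}$. Define $\rho$ on the regular locus by moving $f_m$ to the front and tensoring with $\det(\ker f_m(x))^*$. The exact sequences
\[
0\to\ker f(x)\to\ker (fg)(x)\xrightarrow{f(x)}\ker g(x)\to0
\]
give associative isomorphisms between these determinants. So $\pi^*$ and $\rho$ form a pseudofunctor on $\Comp$. We now extend it across the irregular locus.

On $D^b(\gt)$ let $B_i=\pi_i^*\pi_{i*}$, where $\pi_i$ forgets $F_i$, and let $\theta_i$ be the tensor product with $(F_i/F_{i-1})^*$. We use the following results, valid for $GL_n$ in all characteristics \cite{Ri1,BR,MR}. There are autoequivalences $T_i$ with triangles
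\begin{equation}\label{eq:triangles}
\id\xrightarrow{\text{zip}}B_i\to T_i,\qquad T_i^{-1}\to B_i\xrightarrow{\text{unzip}}\id,
\end{equation}
and with $T_i\OO\cong\OO$ and $\pi_{i*}T_i\cong\pi_{i*}$. The $T_i$ and $\theta_i$ generate an action of the extended affine braid group in which $T_i\theta_{i+1}T_i=\theta_i$. The element $\omega=\theta_1T_1^{-1}\cdots T_{n-1}^{-1}$ generates the subgroup of length zero, and it restricts to $\rho$ on the regular locus. Write $T_y$ for the positive lift of an affine permutation $y$. For dominant $\lambda$, the tensor product $\theta_\lambda$ with $\OO(\lambda)$ is the positive lift of a translation. Moreover $H^{>0}(\gt,\OO(\lambda))=0$ for such $\lambda$, by the corresponding result for the Springer resolution \cite{KLT} and graded Nakayama.

Let $\V\subset D^b(\gt)$ be the smallest subcategory that contains $\OO$ and is closed under sums, summands, the $B_i$ and $\omega^{\pm1}$. Let $\V_\bk$ consist of the summands of its pushforwards to $\gt_\bk$. For $\bk=(1^n)$ the next result gives the tilting bundle of \cite{BM}. We include a proof, using the standard filtrations of \cite{MR}, because we need all characteristics.

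\begin{proposition}\label{prop:tilting}
The category $\V_\bk$ consists of the summands of sums of copies of a tilting vector bundle $\E_\bk$ that generates $D^b(\gt_\bk)$. These categories are preserved by $\pi^*$ and $\pi_*$. Their restrictions to the regular loci are preserved by $\rho^{\pm1}$.
\end{proposition}

\begin{proof}
By \eqref{eq:triangles} and $B_iT_i\cong B_i$, every object of $\V$ is a summand of an iterated extension of objects $T_y\OO$. The complex $R\Gamma(T_y\OO)$ depends only on $S_nyS_n$, which contains a dominant translation. So it lies in degree zero. By adjunction, $\Ext^{i}$ vanishes on $\V$ for $i\neq0$.

For dominant $\lambda$ and $E\in\V$, the object $\theta_\lambda E$ is an iterated extension of objects of $\V[j]$ with $j\geq0$. Hence $R\Gamma(E(\lambda))$ and $R\Hom(E,\OO(\lambda))$ lie in nonpositive degrees. Taking $\lambda$ large shows that $E$ and its dual lie in nonpositive degrees, so $E$ is a vector bundle. The triangulated hull of $\V$ contains all line bundles, so a single $\E\in\V$ generates. Ext vanishing then shows that each object of $\V$ is a summand of a sum of copies of $\E$.

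Now let $\pi:\gt\to\gt_\bk$ and $\Pi=\pi^*\pi_*$. Let $B=B_{i_1}\cdots B_{i_l}$ for a reduced word of the longest element of $\prod S_{k_p}$. Units and counits give maps of Fourier--Mukai kernels
\[
\Pi\to B\Pi\to B\to B\Pi\to\Pi .
\]
The kernel of $\Pi$ is the structure sheaf of $\gt\times_{\gt_\bk}\gt$, a local complete intersection in which the regular locus is dense. On that locus the composite sends $1\otimes1$ to $\sum\partial_{i_1}\cdots\partial_{i_l}(g_j)\otimes g_j^*=1\otimes1$, where $g_j,g_j^*$ are dual bases of $P_{(1^n)}$ over $P_\bk$. So the composite is the identity, $\Pi$ is a summand of $B$, and $\Pi$ preserves $\V$.

It follows that $\E_\bk=\pi_*\E$ is a vector bundle without higher self-extensions. It generates because $\pi^*$ is conservative. Since $\pi_*\pi^*=P_{(1^n)}\otimes_{P_\bk}\id$, an object lies in $\V_\bk$ exactly when its pullback lies in $\V$. This gives stability under pullback, and stability under pushforward is clear. Finally, restriction to the regular locus is fully faithful on vector bundles, and there $\rho^{\pm1}E$ is a summand of $\pi_*\omega^{j}\pi^*E$ for the appropriate $j$.
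\end{proof}

Directed webs therefore act on the categories $\V_\bk$ by additive $\OO(\g)$-linear functors. A web without rotations acts through its singular Bott--Samelson bimodule, so bimodule maps give natural transformations. In particular (W2), (W3) and the isomorphisms (R1)--(R4) hold, by the standard properties of these bimodules. By \eqref{eq:triangles}, the $T_i^{\pm1}$ act through the two-term Rouquier complexes. We use the letters $\rho$ and $\omega$ interchangeably on $\V$.

\subsection{Factorizations on the slice}

Write $V=\kk^N\otimes\kk^d$ and $e(u\otimes v_j)=u\otimes v_{j-1}$, with $v_0=0$. Let $V_d=\kk^N\otimes v_d$ and take the Mirkovi\'c--Vybornov slice $\Sigma=e+\Hom(V,V_d)$. The subspace $V_d$ generates $V$ under every $s\in\Sigma$. So no nonzero matrix commutes with $s$ and kills $V_d$, which says that $\Sigma$ is transverse to all orbits. Hence $X_\bk$ is smooth, of dimension $\sum k_p(N-k_p)$, with trivial canonical bundle. It is empty if some $k_p>N$, since $\dim\ker s\leq N$. The variety $X_\bo$ is the point $F_p=\ker e^p$.

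The group $GL_N$ acts on $\kk^N$ and preserves $\Sigma$. View $\alpha\in\mathfrak t=\operatorname{Spec}R$ as a diagonal matrix acting on the same factor. On $\gt_\bk\times\Sigma\times\mathfrak t$ consider the potential
\[
W=\tr\big((x-\alpha)s\big).
\]
There are three gradings. The cohomological \emph{degree} is $2$ on $x$ and $\alpha$, and $0$ on $s$. The \emph{weight} comes from the $\Gm$ that scales $s$ by $z^2$, scales $x$ and $\alpha$ by $z^{-2}$, and conjugates by $v_j\mapsto z^{2j}v_j$. This action preserves $W$ and contracts $\Sigma$ to $e$. The third grading comes from the diagonal torus of $GL_N$. We normalize the determinants in $\rho$ so that their isomorphisms preserve all gradings.

Let $\M_\bk$ be the idempotent complete derived category of graded coherent factorizations of $W$. We need two standard facts.

First, $\E_\bk$ identifies $\M_\bk$ with the idempotent completion of the homotopy category of factorizations whose terms are pulled back from $\V_\bk$ \cite{ADS,Hi2}. Indeed, the two tilting functors have finite cohomological dimension and commute with $W$, so they act on factorizations, and their unit and counit are termwise quasi-isomorphisms. Webs and complexes of webs therefore act on the categories $\M_\bk$ termwise.

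Second, $\tr(xs)$ is linear in $x$, and the section that defines it vanishes transversely on $X_\bk$. Kn\"orrer periodicity \cite{Is,Hi1} identifies $\M_\bk$ with the category of factorizations of $-\tr(\alpha s)$ on $X_\bk\times\mathfrak t$. This is a local computation with a Koszul complex and holds in any characteristic; compare \cite{MiR}. The equivalence pushes forward to the variety of all triples $(F,s,\alpha)$ and pulls back along the vector bundle with coordinate $x$. So it commutes with tensoring by bundles on the flag variety. By smooth base change it turns $\sS$ into $i_*p^*$ for the correspondence
\begin{equation}\label{eq:corr}
X_\bk\xleftarrow{\ p\ }\{(F',s)\mid F'\text{ refines some }F\text{ with }(F,s)\in X_\bk\}\xrightarrow{\ i\ }X_{\bk'} .
\end{equation}
At $\alpha=0$ we obtain $D^b(X_\bk)$.

In particular $\M_\bk=0$ if some $k_p>N$, which is (R5). The category $\M_\bo$ is that of perfect graded dg $R$-modules, and it is Krull--Schmidt. Let $\one$ correspond to $R$.

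\begin{lemma}\label{lem:linebundles}
If a word in the $T_i^{\pm1}$ and $\omega^{\pm1}$ represents $\theta_\lambda$, then its complex of webs acts on $\M_{(1^n)}$ as the tensor product with $\OO(\lambda)$, up to shift.
\end{lemma}

\begin{proof}
Applied to $E\in\V$, the complex has a single cohomology sheaf, which is a vector bundle. On the regular locus this bundle is naturally isomorphic to $E(\lambda)$, and the isomorphism extends across codimension two. For a factorization, truncation then gives termwise quasi-isomorphisms, and these are invertible in $\M_{(1^n)}$.
\end{proof}

\subsection{Evaluating the circles}

The next lemma is a familiar property of Rouquier complexes.

\begin{lemma}\label{lem:crossing}
Consider adjacent points labeled $(N,1)$, and number the strands of their full split $1,\dots,N+1$. On factorizations we have $T_1^{-1}\cdots T_N^{-1}\sS\cong\sS\sigma$ up to shift, where $\sigma$ is the web $(N,1)\to(1,N-1,1)\to(1,N)$.
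\end{lemma}

\begin{proof}
Let $P=\kk[x_1,\dots,x_{N+1}]$ and $E_j=P[t]/\prod_{i>j}(t-x_i)$, viewed as a bimodule in which $t$ is the dot on the incoming $1$-edge. Then $E_{N+1}=0$, $E_N=\sS$ and $E_1=\sS\sigma$, while $E_0$ passes through the label $N+1$. Let $y$ be the copy of $x_{j+1}$ between $B_j$ and $E_j$. Comparing generators and ranks gives
\[
B_jE_j=E_{j-1}\cdot1\oplus E_{j+1}\cdot(t-y),\qquad B_jE_{j+1}=E_{j+1}\cdot1\oplus E_{j+1}\cdot(t-y).
\]
Apply $T_j^{-1}=[B_j\to\id]$ to the surjection $[E_j\to E_{j+1}]$ and cancel the two pairs of copies of $E_{j+1}$. What remains is $[E_{j-1}\to E_j]$. After $N$ steps we reach $[E_0\to E_1]$, and $E_0$ acts by zero.
\end{proof}

\begin{proposition}\label{prop:geomsystem}
The sums of shifts of the objects $w\one\in\M_\bk$ form an alternating web system.
\end{proposition}

\begin{proof}
We already have (W2) and (W3). For (W4), recall that functions vanishing on the critical locus act nilpotently. Fix $\alpha$ with distinct entries. At a critical point of $W$ we have $sF_p\subset F_{p-1}$, $[x,s]=0$, and $x=\alpha$ on $V_d$. So $V$ is the sum of the $\alpha_i$-eigenspaces of $x$, and $s$ acts on each as one Jordan block of size $d$. Each $\alpha_i$ then occurs at most once on each $F_p/F_{p-1}$, as required.

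Next we compute $C_k\one$ for $k<N$. The case $k=N$ is the same, without the final split. We work in the split Grothendieck group of $\M_\bo$ over $\Q(q)$, where $q^2$ is the shift by the bidegree of a dot. Write $\sim$ for equality up to a scalar and a shift of degree and weight. By (R2) we have $C_k\one\sim\sM\omega^k\sS\one$, with $\sS$ and $\sM$ full. In the braid group $\omega^k=\theta_1\cdots\theta_k\,\tau$, where $\tau$ is the negative permutation braid that brings the last $k$ strands to the front. Their crossings with the other $N-k$ strands of the last block are absorbed by $\sS$. Lemma \ref{lem:crossing} applies to all remaining crossings, so $\tau\sS\one$ is a shift of $w\one$ for a web $w$ without rotations.

The line bundle $\det F_k^*$ is defined on $\gt_{(k,N-k,N^{d-1})}$. So Lemma \ref{lem:linebundles}, the projection formula and Proposition \ref{prop:span}(b) give
\[
C_k\one\sim\pi_*(\det F_k^*)\otimes\one,\qquad \pi:\gt_{(k,N-k,N^{d-1})}\to\gt_\bo,
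\]
where flags are now indexed by dimension. We have $\pi_*(\det F_k^*)=\Lambda^kF_N^*$. By smooth base change it suffices to check this for $d=1$. There $\det F_k^*=\rho\OO$, so its pushforward is a graded free $\OO(\g)$-module of rank $\binom Nk$ by Proposition \ref{prop:tilting}. The lowest graded piece is $\Lambda^kV^*$, which therefore generates. Since $\one$ is supported over the flag of $X_\bo$, we conclude that
\[
C_k\one\cong Y\otimes\Lambda^k(\kk^N)^*\otimes\one
\]
for a vector space $Y$ graded by degree and weight.

Products of circles thus take $\one$ to sums of shifts of $\one$. By Proposition \ref{prop:span}(a) and Krull--Schmidt, so do all closed webs. Adjunction gives (W1). Now \eqref{eq:decomp} applies and shows that $\dim Y=1$. The torus weights of $C_k\one$ are distinct, so its weight summands are preserved by the dots. They are therefore the summands in \eqref{eq:decomp}, which proves (W5).

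At $\alpha=0$ all of $GL_N$ acts, compatibly with the structure maps, and $U\cong(\kk^N)^*$. The image of $\nu$ in $U\otimes U$ is a $GL_N$-stable space of bilinear forms with zero diagonal entries. Such forms are alternating.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}\label{sec:proofext}

For a directed web $w$ from $\bo$ to $\bk$, let $\F_w\in D^b(X_\bk)$ be the specialization of $w\one$ at $\alpha=0$, suitably shifted. It is supported on $Z_\bk$, since all functors are linear over $\OO(\Sigma)$. Hom spaces are free over $R$, so they commute with specialization. Theorem \ref{thm:rigidity}, Lemma \ref{lem:foamalt} and Proposition \ref{prop:geomsystem} give isomorphisms
\[
\brak{\b vw}\cong\Hom(v\one,w\one),\qquad \brak{\b vw}\otimes_R\kk\cong\Ext^*(\F_v,\F_w)
\]
that respect multiplication.

The sum of degree and weight vanishes on $R$ and on structure maps, and takes one value on $t_1,\dots,t_N$. By \eqref{eq:winding} we can twist the objects $w\one$ by characters of $\Gm$ so that
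\begin{equation}\label{eq:pure}
\text{every morphism of degree $i$ between them has weight $-i$.}
\end{equation}

\begin{lemma}\label{lem:generate}
The $\F_w$ generate the category $D_Z(X_\bk)$ of complexes supported on $Z_\bk$ as a thick subcategory.
\end{lemma}

\begin{proof}
The identity is a summand of $\sM\sS$, so we may take $\bk=(1^n)$. The thick subcategory in question is nonzero and stable under the $B_i$. It is stable under line bundles by Lemma \ref{lem:linebundles}. By \cite{Th}, if it contains a complex with support $Z'$ then it contains all complexes supported on $Z'$. Suppose that $F\in Z'$ and $eF_{i+1}\subset F_{i-1}$. Then $B_i\OO_F$ is supported on the whole line obtained by varying $F_i$. Applying $B_i$ to a generator of the complexes supported on $Z'$, we can enlarge $Z'$ by all such lines. Any two $e$-stable flags are joined by a chain of at most $\binom n2$ such lines, because a minimal gallery between them consists of $e$-stable flags.
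\end{proof}

Shift the $\F_w$ simultaneously in degree and weight. By \eqref{eq:pure} and the lemma, the resulting objects form a generating tilting subcategory of the equivariant category. The latter is therefore the bounded homotopy category of their summands. So the indecomposable summands give a basis of $K_0^{\Gm}(Z_\bk)$ over $K_0^{\Gm}(\mathrm{pt})$, and their number is the rank of $K_0(Z_\bk)$. The Spaltenstein variety $Z_\bk$ has an affine paving with one cell for each state; see \cite{BO}.

This number does not change when labels $N$ are appended to $\bk$. By Lemma \ref{lem:directed}, every web is then a sum of shifts of the indecomposables already found. This defines $\F_w$ for all webs, and shows that the finite sets required in Section \ref{sec:foams} exist. For $N=2,3$ the sets of webs used in \cite{AKZ} have the required property, by the local direct sum decompositions. Theorem \ref{thm:ext} follows. \qed

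\section{Exotic sheaves and Koszul duality}\label{sec:koszul}

\subsection{Exotic sheaves}

Let $X=X_{(1^n)}$ and $j:X\hookrightarrow\gt$. Put $\T=j^*\E$ and $A=\End(\T)$. By transversality and base change, $\T$ is a tilting generator and $A$ is a quotient of $\End(\E)$. An object $M\in D_Z(X)$ is an \emph{exotic sheaf} if $R\Hom(\T,M)$ lies in degree zero. The bundle $\E$ defines a t-structure on $D^b(\gt)$ in the same way. For it, $B_i$ and $\omega$ are exact, since their adjoints preserve $\V$. The functor $j_*$ is exact and fully faithful on hearts, and it preserves simple objects.

From now on we twist the Kn\"orrer equivalence for $X$ by $\OO(-\varrho)$, where $\varrho=(n-1,\dots,1,0)$. The split $\sS_i$ at the points $i,i+1$ becomes $\OO(-\varrho)\otimes i_*p^*$, so that $\pi_{i*}j_*\sS_i=0$. Put $U_i=\sS_i\sM_i[1]$. By \cite{KT,Ri1}, the braid group action restricts to $X$, compatibly with $j_*$, and the restriction $T_i^X$ of $T_i$ is the inverse spherical twist of $\sS_i$. Thus the zip and the unzip give triangles
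\begin{equation}\label{eq:Xtriangles}
U_i\to T_i^X\to\id,\qquad \id\to(T_i^X)^{-1}\to U_i .
\end{equation}
If $U_i$ is given the same equivariant structure in both triangles, then the two copies of $\id$ differ in weight by $2$. Up to shift, $T_i^X$ is also the action of the Rouquier complex on factorizations. By Lemma \ref{lem:linebundles}, rotation therefore acts on $D_Z(X)$ as a shift of the exact functor $\omega^X$.

\begin{proposition}\label{prop:simple}
If $\operatorname{char}\kk=0$ or $N=2$, then the indecomposable summands of the $\F_w$ on $X$ are the shifts of the simple exotic sheaves.
\end{proposition}

\begin{proof}[Proof in characteristic zero]
We use the theorem of \cite[Sections 5 and 6]{BM} that the indecomposable summands of $\T$ have equivariant structures for which the basic algebra of $A$ is nonnegatively graded, with semisimple part of weight zero. It is stated there for the Slodowy slice. That slice is $\Gm$-equivariantly conjugate to $\Sigma$, because both are graded cross-sections of the same unipotent group action \cite{GG}.

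Call a sum of shifts of simple exotic sheaves \emph{semisimple}. We claim that $U_iL$ is semisimple for each simple $L$. The argument is the usual one for wall-crossing functors. If $B_ij_*L=0$ then $T_i^XL\cong L[1]$ by \eqref{eq:triangles}, and so $U_iL\cong L[1]\oplus L[-1]$.

Otherwise the zip is injective on $j_*L$ and the unzip is surjective. Hence $(T_i^X)^{\pm1}L$ are exotic sheaves. By \eqref{eq:Xtriangles} so is $U_iL$, and we get exact sequences
\[
0\to U_iL\to T_i^XL\to L\to0,\qquad 0\to L\to(T_i^X)^{-1}L\to U_iL\to0 .
\]
Every composition factor $L'$ of $U_iL$ satisfies $B_ij_*L'=0$. Therefore $\Hom(T_i^XL,L')=\Hom(L,L'[-1])=0$, and $T_i^XL$ has simple head $L$. Dually, $(T_i^X)^{-1}L$ has simple socle $L$. By positivity, the weights of $U_iL$ as a module over the basic algebra lie strictly between the weights of these two copies of $L$, which differ by $2$. So $U_iL$ lies in a single weight and is semisimple.

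Rotation also preserves semisimple objects. So does every full merge and split $\Pi$, being a summand of a product of the $B_i$. Consider the full split $\sS$ of $\bo$, and choose a simple $L$ with $\sM L\neq0$. Since $X_\bo$ is a point, $\sS\one$ is a shifted summand of $\sS\sM L$, and hence is semisimple. Every $\F_w$ is a summand of an object obtained from $\sS\one$ by rotations and functors $\Pi$, so it is semisimple too. All simple objects occur, by Lemma \ref{lem:generate}.
\end{proof}

\begin{proof}[Proof for $N=2$]
The Ext algebra of the objects $\F_a$, for annular matchings $a$, is $\b H^{(1^n)}$. It is nonnegatively graded, and its degree zero part is spanned by the idempotents $1_a$ \cite{AKZ}. By Lemma \ref{lem:generate}, the $\F_a$ are the simple objects in the heart $\mathcal H$ of a bounded t-structure on $D_Z(X)$. If $a$ is in the image of $\sS_i$ then $T_i^X\F_a\cong\F_a[1]$. Otherwise $U_i\F_a$ is again a matching. So $T_i^X$ is right exact for $\mathcal H$, and its inverse is left exact. The functor $\omega^X$ permutes the $\F_a$ up to a common shift, and the shift is zero because $\omega^n\cong\id$.

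The functor $R\Gamma$ kills the images of $\sS_1,\dots,\sS_{n-1}$. Only one matching $a_0$ lies in none of them, namely the one whose arcs are all nested around the basepoint. For any $M$, the complex $R\Gamma(M)$ is thus an iterated extension of shifts of $R\Gamma(\F_{a_0})$, in order of increasing degree. The lowest cohomology of the first term and the highest cohomology of the last term survive. Taking for $M$ a skyscraper sheaf shows that $R\Gamma(\F_{a_0})$ lies in one degree. After a common shift, $R\Gamma$ is exact on $\mathcal H$.

By \eqref{eq:triangles}, $\E$ is a summand of an iterated extension of objects $b\,\OO$, where $b$ is a word in the $T_i$ and $\omega^{\pm1}$. For $M\in\mathcal H$ the complex $R\Hom(j^*b\,\OO,M)=R\Gamma(b^{-1}M)$ lies in nonnegative degrees. Using the $T_i^{-1}$ instead gives the opposite bound. Hence $\mathcal H$ consists of exotic sheaves. Nested hearts of bounded t-structures are equal.
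\end{proof}

\subsection{Proof of Theorem \ref{thm:koszul}}

Let $\sS:D^b(X_\bk)\to D^b(X)$ be the full split and $l=\sum\binom{k_p}2$. The left adjoint of $\sS$ is $\sM[2l]$. As in \cite[Section 4]{BM}, call $M\in D_Z(X_\bk)$ exotic if $\sS M$ is exotic. Put
\[
\T_\bk=\sM\T[2l],\qquad A_\bk=\End(\T_\bk).
\]

Let $L_1,L_2,\dots$ be the indecomposable summands of the $\F_w$ on $X_\bk$. By (W2), the algebra $\Ext^*(\sS L_i,\sS L_i)$ is generated by the local algebra $\Ext^*(L_i,L_i)$ and central nilpotent elements. So $\sS L_i$ is indecomposable. By Proposition \ref{prop:simple} we can shift $L_i$ so that $\sS L_i$ is a simple exotic sheaf.

\begin{lemma}
The object $\T_\bk$ is a tilting generator of $D^b(X_\bk)$.
\end{lemma}

\begin{proof}
It generates because $\sS$ is conservative. We must show that the complex of $A$-modules $G=R\Hom(\T,\sS\T_\bk)=R\End(\T_\bk)$ lies in degree zero. For a simple exotic sheaf $L$ on $X$, the object $\sM L$ is a sum of objects $L_i[-m]$. There are no negative extensions between $L$ and $\sS L_i$ in either direction, so the two adjunctions give $0\leq m\leq2l$. Hence
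\[
\Ext^*(\sS\T_\bk,L)=\Ext^*(\T,\sS\sM L)
\]
lies in degrees $[0,2l]$. The minimal graded projective resolution of $G$ therefore lies in degrees $[-2l,0]$.

By Grothendieck duality, $A$ is a Cohen--Macaulay $\OO(\Sigma)$-module of dimension $\dim X$. The cohomology of $G$ is supported on the image of $X_\bk$, whose dimension is at most $\dim X-2l$. The acyclicity lemma of Peskine and Szpiro now shows that $G$ has cohomology only in degree zero.
\end{proof}

The $A_\bk$-module $R\Hom(\T_\bk,L_i)=R\Hom(\T,\sS L_i)$ is simple, because it is already simple over $A$. By Lemma \ref{lem:generate} these are all the simple modules supported at $e$, that is, all the graded simple modules. Thus the basic algebra of $\b H^\bk$ is the Ext algebra of the graded simple $A_\bk$-modules. By \eqref{eq:pure} we can grade these modules so that $\Ext^i$ has weight $-i$. For $i=1$ this says that the basic algebra of $A_\bk$ is generated in weight one over its idempotents. For all $i$ it says that this algebra is Koszul. Its Ext algebra is then its Koszul dual and is itself Koszul \cite{BGS}.

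For the equivariant statement, set $\alpha_N=0$ and write $\tr(\alpha s)=\sum_{i<N}\alpha_i\mu_i$. We claim that $Y=\mu^{-1}(0)$ has codimension $N-1$ in the connected variety $X_\bk$. If $N=2$, we need only that $\mu_1\neq0$ on $X$. Some nilpotent $s\in\Sigma$ has a nonzero block in $\End(V_d)$, and conjugating by $GL_2$ makes the first diagonal entry of this block nonzero. In characteristic zero, $\mu$ is the moment map of a faithful torus action on the symplectic variety $X_\bk$. Consider a point whose stabilizer has dimension $u$. The fixed locus of the stabilizer has codimension at least $u$, and $\mu$ has rank $N-1-u$ along it at that point. This gives the claim.

Since $Y$ is a complete intersection, the factorizations of $-\sum\alpha_i\mu_i$ form the category $D^b(Y)$ \cite{Is,MiR}. Specialization at $\alpha=0$ becomes pushforward to $X_\bk$. The algebra $A_\bk$ is Cohen--Macaulay of dimension $\dim X_\bk$, again by duality, so $\mu$ is a regular sequence on it. Hence $\T_\bk|_Y$ is a tilting generator with endomorphism algebra $A_\bk/(\mu)$. Homogeneous idempotents lift from $\b H^\bk$ to $H^\bk/(\alpha_N)$. So the indecomposable summands of webs push forward to the $L_i$, and they are the graded simple $A_\bk/(\mu)$-modules. Their Ext algebra is the basic algebra of $H^\bk/(\alpha_N)$. We conclude by \eqref{eq:pure} as before. \qed

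\subsection{Applications}\label{sec:applications}

Let $H^d_\A$ be the annular arc algebra of \cite{AKZ} on $2d$ points, defined over $\Z[\alpha_1,\alpha_2]$. In terms of the shifted dot $X-\alpha_2$, its structure constants are polynomials in $\alpha_1-\alpha_2$. So $H^d_\A$ is a polynomial ring in the central variable $\alpha_2$ over $H^d_\A/(\alpha_2)$, and the Koszulity question concerns this quotient.

\begin{corollary}
For $d\geq1$ the rings $H^d_\A/(\alpha_2)$ and $H^d_\A/(\alpha_1,\alpha_2)$ are Koszul over $\Z$: their degree zero parts have linear projective resolutions. In particular they are quadratic.
\end{corollary}

\begin{proof}
In each internal degree $j$, the reduced bar complex is a finite complex of finitely generated free abelian groups. By Theorem \ref{thm:koszul} its homology over every field lies in homological degree $j$. So its integral homology lies in that degree and is free.
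\end{proof}

\begin{remark}
The relations listed in \cite[Section 2.4]{AKZ} do not span all quadratic relations. Suppose that four arcs bound a common region without the puncture. Surgery on two of them, followed by the reverse surgery, gives $y_{ij}=X_i+X_j-\alpha_1-\alpha_2$. The relation $y_{12}+y_{34}=y_{13}+y_{24}$ involves only paths that do not appear in that list.
\end{remark}

The next statement includes the converse of the indecomposability test for annular $SL(3)$ webs in \cite{AKZ}. Its planar analogue is due to Robert \cite{Ro}.

\begin{corollary}
Let $\operatorname{char}\kk=0$. The projective module of an annular web $w$ is indecomposable if and only if the graded rank of $\End(w)$ over $R$ lies in $1+q\Z[q]$.
\end{corollary}

\begin{proof}
If the module is indecomposable, then $\F_w$ is a shift of a simple object $L$, and the graded rank is the Poincar\'e polynomial of $\Ext^*(L,L)$. Conversely, the condition says that the only endomorphisms of degree zero are scalars.
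\end{proof}

\begin{corollary}
Let $\operatorname{char}\kk>N$. The principal block of the restricted enveloping algebra of $\mathfrak{sl}_N$ is Morita equivalent to the annular web algebra $\b H^{(1^N)}$.
\end{corollary}

\begin{proof}
Here $d=1$ and $\Sigma=\g$. At $\alpha=0$ the object $\one$ is the Koszul factorization of $\tr(xs)$, and $w\one$ is its tensor product with $w\OO\in\V$. The algebra $\End(\E)$ is Cohen--Macaulay, hence free over $\OO(\g)$. So $\b H^{(1^N)}$ is Morita equivalent to the fiber of $\End(\E)$ at $0\in\g$. By \cite[Section 1]{BM}, this fiber is Morita equivalent to the principal block.
\end{proof}

Finally, present an annular link by a closed directed web with crossings between $1$-labeled edges. Assign the functors \eqref{eq:corr} and their adjoints to vertices, $\rho$ to rotations, and spherical twists to crossings. The composite acts on $D^b(X_\bo)$, and so produces a bigraded vector space. A comparison of this kind of invariant with annular link homology was anticipated in \cite{AN,We}.

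\begin{corollary}
Up to an overall regrading, this vector space is the annular Khovanov--Rozansky homology of \cite{Akh} at $\alpha=0$. For $N=2$ it is annular Khovanov homology.
\end{corollary}

\begin{proof}
The twists are cones of zips and unzips. So the vector space is computed by a spectral sequence whose first page is the cube of resolutions. By Theorem \ref{thm:rigidity} this cube is isomorphic to the cube of foam state spaces. The higher differentials vanish by \eqref{eq:pure}.
\end{proof}

\end{document}
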